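# Universal regular homomorphisms need not exist

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth complex projective fourfolds whose algebraically trivial 1-cycles admit surjective regular homomorphisms onto abelian varieties of arbitrarily large dimension. This answers negatively Murre's question on the existence of universal regular homomorphisms. Counterexamples exist in every dimension and codimension in which the question was open, even among varieties whose intermediate Jacobians all vanish. We also construct Griffiths groups with a free direct summand of infinite rank.

## 1. Introduction

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field. Let $A^p(X)\subset CH^p(X)$ be the group of algebraically trivial classes. Following Samuel [Sa], a homomorphism $\phi$ from $A^p(X)$ to an abelian variety is *regular* if
$$u\mapsto \phi(Z_u-Z_{u_0})$$
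is a morphism for every smooth pointed variety $(U,u_0)$ and every $Z\in CH^p(U\times X)$. It is *universal* if every regular homomorphism factors through it by a unique homomorphism of abelian varieties. Its target, the *algebraic representative*, is then the codimension $p$ analogue of the Picard and Albanese varieties.

Murre [GMV, p. 132] asked whether a universal regular homomorphism always exists.

### Previous results

* It exists for $p=1$ and $p=d$, by the classical theory. It exists for $p=2$ by a theorem of Murre [Mu]; see also Kahn [Ka1]. Over $\mathbb C$ it is the Abel–Jacobi map in these cases.
* Walker [Wa] lifted the Abel–Jacobi map along an isogeny. Ottem and Suzuki [OS] showed that this isogeny can be nontrivial for $3\le p\le d-1$, so the Abel–Jacobi map need not be universal. On their fourfold, Walker's lift is universal.
* Two questions remained open: whether Walker's lift is always universal, and whether a universal regular homomorphism always exists. See [Su, Questions 3.1 and 3.2] and the introduction of [ACV1].
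* Ayoub and Barbieri-Viale [ABV, §3.3] constructed a universal object in the larger category of 1-motivic sheaves: the higher Picard sheaf $\mathrm{Pic}^p(X,0)=\mathrm{Alb}(CH^p_{/X})$. Their construction gives no bound on its size.

### New results

We consider smooth complex projective surfaces $S$ with the following property.

> $(*)$ There are a smooth projective surface $V$ with a non-isotrivial genus one fibration and a class $\zeta\in CH^2(V\times S)$ such that $\zeta^*:H^0(S,\Omega^2)\to H^0(V,\Omega^2)$ is nonzero.

The Fermat quartic $x_0^4-x_1^4=x_2^4-x_3^4$ satisfies $(*)$ with $V=S$. Indeed, it is fibred by the curves
$$x_0^2+x_1^2=s(x_2^2+x_3^2),\qquad s(x_0^2-x_1^2)=x_2^2-x_3^2,$$
whose modulus is the nonconstant cross-ratio of $\pm s,\pm s^{-1}$. Every projective K3 surface satisfies $(*)$, because it is covered by a non-isotrivial family of genus one curves [CG, Theorem A]. So does every abelian surface, through its Kummer surface.

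**Theorem A.** *Let $S$ satisfy $(*)$. Let $t,a_1,a_2,a_3\in\mathbb C$ be algebraically independent over a countable field of definition of $S$. Consider the smooth projective curves*
$$E:\ y^2=x(x-1)(x-t),\qquad C:\ y^2=x(x-1)(x-a_1)(x-a_2)(x-a_3).$$
*Let $J$ be the Jacobian of $C$, and let $X=C\times S\times E$. There are 1-cycles $z_1,z_2,\dots$ on $S\times E$ and regular homomorphisms $\phi_1,\phi_2,\dots:A^3(X)\to J$ such that*
$$\phi_i(\xi\times z_j)=\delta_{ij}\,\xi\qquad\text{for all }\xi\in J(\mathbb C)=A^1(C).$$
*Thus $(\phi_1,\dots,\phi_N):A^3(X)\to J^N$ is surjective for every $N$, and $A^3(X)$ has no universal regular homomorphism.*

Call $A^p(X)$ *unbounded* if it has surjective regular homomorphisms onto abelian varieties of arbitrarily large dimension. This rules out a universal one.

**Theorem B.** *Let $3\le p\le d-1$.*

1. *There is a simply connected smooth complex projective $d$-fold with no cohomology in odd degrees for which $A^p$ is unbounded.*
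2. *If $d\ge5$, there is a complex abelian variety of dimension $d$ for which $A^p$ is unbounded.*

So, for $1\le p\le d$, universal regular homomorphisms exist on all smooth complex projective $d$-folds exactly when $p\in\{1,2,d\}$. Both questions in [Su] have a negative answer.

**Corollary C.** *For $X$ as in Theorem A, the sheaf $\mathrm{Pic}^3(X,0)$ has $J^N$ as a direct summand for every $N$. In particular, its connected part is not a finitely generated 1-motivic sheaf.*

**Theorem D.** *For $S$ and $E$ as in Theorem A, the Griffiths group of 1-cycles on $S\times E$ has a free abelian direct summand of infinite rank.*

Clemens [Cl] proved that Griffiths groups can have infinite rank. Building on work of Bloch–Esnault, Schoen and Rosenschon–Srinivas, Totaro [To] proved that they can be infinite modulo every prime; see also Diaz [Di]. Theorem D implies both properties, and its proof uses no $p$-adic Hodge theory.

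Our examples involve transcendental parameters. We make no claim about varieties over $\overline{\mathbb Q}$ or in positive characteristic.

### Method

In §3 we construct infinitely many independent homomorphisms $\lambda:CH_1(S\times E)\to\mathbb Z$. In §4 we turn each into a regular homomorphism. The idea is that a suitable correspondence $Z$ from a variety $W$ to $S\times E$ defines a $\mathbb Q$-divisor class on $W$, whose degree on a curve $\gamma$ is $\lambda(Z_*\gamma)$. If $W$ is the total space of a family of products $P\times C$ of curves, this class gives an element of $\mathrm{Hom}(J(P),J)\otimes\mathbb Q$. We show that these elements have no denominators and glue to a map on $A^3(X)$.

Several ingredients have predecessors. Exterior products with a generic curve, studied by degeneration, are due to Schoen [Sch]. Producing independent cycles by isogenies is Nori's idea [No]. Cycles like those of §3 appear in [Ka2]. Lemma 4.3 is an infinitesimal argument in the style of Green, Voisin and Nori. Our use of Roitman's theorem follows [ACV2].

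## 2. Preliminaries

Varieties are irreducible, and Chow groups have integer coefficients. Our algebraically closed ground fields are abstractly isomorphic to $\mathbb C$. We use the following standard facts.

* $A^p(X)$ is generated by classes $Z_*c$, where $P$ is a smooth projective curve, $Z\in CH^p(P\times X)$, and $c$ is a point of the Jacobian $J(P)$. In particular, $A^p(X)$ is divisible.
* $CH^p(X)/A^p(X)$ is countable.
* A correspondence followed by a regular homomorphism is regular.
* With rational coefficients, numerical equivalence agrees with algebraic equivalence for divisors, and with homological equivalence for 1-cycles [Li].

Let $Y$ be a smooth projective threefold and $U$ a smooth quasi-projective variety. A class $Z\in CH^3(U\times Y)$ induces Mumford's pull-back
$$Z^*:H^0(Y,\Omega^3)\to H^0(U,\Omega^3).$$
It is defined by the cycle class in $H^3(U\times Y,\Omega^3)$, the Künneth formula and Serre duality. It is additive in $Z$ and commutes with pull-back in $U$. For $U$ projective over $\mathbb C$, it is the restriction of the usual action on $H^3$.

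Call $Z$ **null** if $Z^*=0$. This can be checked on any dense open subset of $U$.

**Definition 2.1.** A homomorphism $\lambda:CH_1(Y)\to\mathbb Z$ is **admissible** if $\lambda(Z_*\gamma)=0$ whenever $W$ is smooth projective, $Z\in CH^3(W\times Y)$ is null, and $\gamma\in CH_1(W)$ is numerically trivial.

We will use the next lemma in genus one and in genus two.

**Lemma 2.2.** *Let $e_1,\dots,e_{2g}\in\mathbb C$ be distinct. Let $t$ be a nonconstant rational function on a smooth complex projective curve $B$. Let $V\to B$ be a smooth projective surface with generic fibre*
$$y^2=(x-t)\prod_i(x-e_i).$$
*Then $H_1(V,\mathbb Z)\to H_1(B,\mathbb Z)$ is an isomorphism. Consequently $H^2(V,\mathbb Z)$ is torsion-free, and every numerically trivial line bundle on $V$ is pulled back from $B$.*

*Proof.* Since $H_1$ is a birational invariant, we may assume that $V$ contains a resolution of the surface given by the equation. The point at infinity gives a section. The part of $V$ over a small Zariski open subset of $B$ is a fibre bundle, and its $H_1$ surjects onto $H_1(V)$. So $H_1(V)$ is generated by the homology of the section and of a general fibre $V_b$. It suffices to show that $H_1(V_b)$ maps to zero.

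Join $t(b)$ to the $e_i$ by arcs that meet only at $t(b)$. Choose them so that their interiors avoid the branch values of $t$ and the images of singular fibres. Their preimages under $x:V_b\to\mathbb P^1$ are circles $\delta_1,\dots,\delta_{2g}$ forming a basis of $H_1(V_b,\mathbb Z)$.

Lift the $i$-th arc to a path in $B$ starting at $b$. Along this path, $\delta_i$ moves into an arbitrarily small neighbourhood of the node $(e_i,0)$ of the limiting fibre. There the surface has a local analytic equation $uv=s^m$. The resolution of a small neighbourhood of this point is simply connected. Hence $\delta_i=0$ in $H_1(V,\mathbb Z)$.

It follows that $H^2(V,\mathbb Z)$ is torsion-free and that $\mathrm{Pic}^0(B)\to\mathrm{Pic}^0(V)$ is an isomorphism. A numerically trivial line bundle has torsion, hence zero, Chern class. It therefore lies in $\mathrm{Pic}^0(V)$. ∎

## 3. Integer-valued invariants of 1-cycles

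In this section $t$ is an indeterminate, $k=\overline{\mathbb C(t)}$, and $E/k$ is the curve $y^2=x(x-1)(x-t)$. Let $S$ satisfy $(*)$, and put $Y=S_k\times E$.

**Proposition 3.1.** *There is a surjection $\rho:CH_1(Y)\to\Lambda$ onto a free abelian group of countably infinite rank such that $\mu\circ\rho$ is admissible for every homomorphism $\mu:\Lambda\to\mathbb Z$. Moreover $\rho([-1]_E^*z)=-\rho(z)$.*

### Construction of $\rho$

For a smooth complex projective surface $V$, let $T(V)$ be the orthogonal complement of the divisor classes in $H^2(V,\mathbb Z)/\text{torsion}$. The intersection form on $T(V)$ is nondegenerate, and $T(V)\cap NS(V)_{\mathbb Q}=0$. Hence $T(V)$ injects into $H^2(U,\mathbb Q)$ for every dense Zariski open $U\subset V$. The lattice $T(V)$ is a birational invariant, and dominant rational maps of surfaces induce injective pull-backs on it.

A class $\zeta\in CH^2(V\times S)$ induces $\zeta^*:T(S)\to T(V)$, because its transpose preserves divisor classes. If $\zeta$ is supported over a curve in $V$, the image of $\zeta^*$ also lies in $NS(V)_{\mathbb Q}$, so it is zero. Thus this map depends only on the restriction of $\zeta$ over the generic point of $V$.

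For a finite extension $F\subset k$ of $\mathbb C(t)$, let $V_F\to B_F$ be the minimal elliptic surface with generic fibre $E_F$. Its monodromy group has finite index in $SL_2(\mathbb Z)$. Put
$$\mathbb T=\varinjlim_F T(V_F).$$
This group is torsion-free. A class $z\in CH_1(Y)$ is defined over some $F$ and extends to a class $\zeta\in CH^2(V_F\times S)$. Define
$$\rho(z)=\zeta^*\in\mathrm{Hom}(T(S),\mathbb T).$$
By the preceding paragraph, $\rho$ is a well-defined homomorphism. Let $\Lambda$ be its image.

Let $\pi:U\to B^\circ$ be the restriction of $V_F$ to a small affine open subset of $B_F$. Classes in $T(V_F)$ have degree zero on fibres, so $T(V_F)$ injects into $H^1(B^\circ,R^1\pi_*\mathbb Q)$. On this group $[-1]_E$ acts as $-1$. This proves the last assertion of Proposition 3.1.

### Freeness

**Lemma 3.2.** *Every finite rank subgroup of $\mathbb T$ is finitely generated.*

*Proof.* Such a subgroup lies in the saturation of some $T(V)$, where $V=V_F$. We show that this saturation is contained in the dual lattice of $T(V)$.

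Suppose that $\alpha\in T(V)$ becomes $n\alpha'$ in $T(V')$, where $V'=V_{F'}$. We may assume that $F'/F$ is Galois, with group $G$. By Lemma 2.2, the groups $H^2(V,\mathbb Z)$ and $H^2(V',\mathbb Z)$ are torsion-free. So $\alpha'$ is a $G$-invariant class in $H^2(V',\mathbb Z)$.

Choose an affine open $B^\circ\subset B_F$ over which $V$ is smooth and $B_{F'}$ is étale. Let $U\subset V$ and $U'\subset V'$ be its preimages, with zero sections $O$ and $O'$. The monodromy on $H^1$ of a fibre has no nonzero invariants, and $O'$ is an affine curve. Therefore
$$H^0(U',O';\mathbb Z)=H^1(U',O';\mathbb Z)=0,\qquad H^2(U',O';\mathbb Z)=H^2(U',\mathbb Z).$$
The same holds for $(U,O)$. The Cartan–Leray spectral sequence of the covering $(U',O')\to(U,O)$ now gives
$$H^2(U,\mathbb Z)\xrightarrow{\ \sim\ }H^2(U',\mathbb Z)^G.$$

Thus $\alpha|_U$ is divisible by $n$. The kernel of $H^2(V,\mathbb Z/n)\to H^2(U,\mathbb Z/n)$ is generated by the components of $V\setminus U$. So $\alpha$ is congruent modulo $n$ to a divisor class. Hence $\alpha\cdot\beta\in n\mathbb Z$ for all $\beta\in T(V)$, which says that $\alpha/n$ lies in the dual lattice. ∎

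Since $\Lambda$ embeds in a finite power of $\mathbb T$, its finite rank subgroups are finitely generated. In particular, it has no nonzero divisible subgroup. So $\rho$ kills $A^2(Y)$, and $\Lambda$ is countable.

Pontryagin's criterion [Fu, Theorem 19.1] states that a countable torsion-free abelian group is free if all its finite rank subgroups are free. Hence $\Lambda$ is free.

### Infinite rank

The geometric generic fibre of a non-isotrivial genus one fibration has transcendental $j$-invariant. So the surface in $(*)$ is rationally dominated by some $V_F$. There are therefore $z\in CH_1(Y)$ and $\omega\in H^0(S,\Omega^2)\subset T(S)_{\mathbb C}$ such that
$$\eta=\rho(z)(\omega)$$
is a nonzero holomorphic 2-form on $V_F$.

Embed $k$ over $\mathbb C$ in the Puiseux field $\bigcup_m\mathbb C((q^{1/m}))$ so that $E$ becomes the Tate curve $\mathbb G_m/q^{\mathbb Z}$, with coordinate $u$. Write
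$$\eta=f(q)\,\frac{dq}{q}\wedge\frac{du}{u}.$$
After enlarging $F$, the reduction at the corresponding place is multiplicative. There the relative dualizing sheaf is generated by $du/u$, and $\Omega^1_{B_F}$ is generated by $d(q^{1/m})$ for some $m$. Since $\eta$ is holomorphic, $e=\mathrm{ord}_q f$ is strictly positive.

For $n\ge1$, let $\sigma_n$ be the automorphism $q^r\mapsto q^{nr}$ of the Puiseux field. It preserves $k$, which is the algebraic closure of $\mathbb C(j(q))$, because $j(q)$ and $j(q^n)$ are algebraically dependent. The isogeny
$$\mathbb G_m/q^{\mathbb Z}\to\mathbb G_m/q^{n\mathbb Z},\qquad u\mapsto u^n,$$
descends to an isogeny $E\to E^{\sigma_n}$ over the algebraically closed field $k$. Compose it with the projection $E^{\sigma_n}\to E$. This gives a finite flat endomorphism $\psi_n$ of $E$ as a $\mathbb C$-scheme.

For suitable $F'$, the map $\psi_n$ induces a dominant rational map $V_{F'}\dashrightarrow V_F$. Therefore
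$$\rho(\psi_n^*z)(\omega)=\psi_n^*\eta=n^2f(q^n)\,\frac{dq}{q}\wedge\frac{du}{u}.$$
The coefficients have distinct orders $ne$, so these forms are linearly independent. Hence $\Lambda$ has infinite rank.

### Admissibility

Let $W/k$ be smooth projective of dimension $w$. Let $Z\in CH^3(W\times Y)$ be null, and let $\gamma\in CH_1(W)$ be numerically trivial. We show that $\rho(Z_*\gamma)=0$.

Spread the data out over an affine open $B^\circ\subset B_F$. We get smooth projective families $\mathcal W$ and $\mathcal E$, and classes
$$\mathcal Z\in CH^3(\mathcal W\times_{B^\circ}\mathcal E\times S),\qquad \tilde\gamma\in CH^{w-1}(\mathcal W).$$
Write $\mathcal H^i_{\mathcal W}$ and $\mathcal H^i_{\mathcal E}$ for the local systems of rational cohomology of the fibres.

All these data are defined over a countable field. So for very general $b\in B^\circ(\mathbb C)$, some field isomorphism $k\cong\mathbb C$ carries the original data to their fibres at $b$. Hence $\mathcal Z_b$ is null and $\tilde\gamma_b$ is numerically trivial. In particular $[\tilde\gamma_b]=0$ in rational cohomology.

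Consider the morphism of local systems
$$\mathcal Z^*:T(S)_{\mathbb Q}\otimes\mathcal H^1_{\mathcal E}\to\mathcal H^3_{\mathcal W}.\tag{1}$$
Since $\mathcal H^1_{\mathcal E}$ is absolutely irreducible, the kernel is $T'\otimes\mathcal H^1_{\mathcal E}$ for a subspace $T'\subset T(S)_{\mathbb Q}$. Since $\mathcal Z_b$ is null, $T'_{\mathbb C}$ contains $H^{2,0}(S)$. The orthogonal complement of $T'$ in $T(S)_{\mathbb Q}$ thus consists of rational $(1,1)$-classes. It is zero by the Lefschetz $(1,1)$ theorem. So the morphism (1) is zero.

Fix $\beta\in T(S)$ and define
$$\Theta:H^{2w-2}(\mathcal W,\mathbb Q)\to H^2(\mathcal E,\mathbb Q),\qquad \Theta(v)=\mathrm{pr}_{\mathcal E*}\big([\mathcal Z]\cup \mathrm{pr}_{\mathcal W}^*v\cup\mathrm{pr}_S^*\beta\big).$$
This is the action of a relative cohomological correspondence, so it respects the Leray spectral sequences over $B^\circ$. The induced map $\mathcal H^{2w-3}_{\mathcal W}\to\mathcal H^1_{\mathcal E}$ is, up to sign, the transpose of $\mathcal Z^*(\beta\otimes-)$. It therefore vanishes.

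The class $[\tilde\gamma]$ vanishes on the fibres, and $B^\circ$ is an affine curve. So $[\tilde\gamma]$ lies in $H^1(B^\circ,\mathcal H^{2w-3}_{\mathcal W})$, and $\Theta[\tilde\gamma]=0$. But $\Theta[\tilde\gamma]$ is the restriction to $\mathcal E$ of $\rho(Z_*\gamma)(\beta)\in T(V_F)$, and restriction is injective on $T(V_F)$. This completes the proof of Proposition 3.1. ∎

## 4. From admissible invariants to regular homomorphisms

Let $k$ be any field isomorphic to $\mathbb C$, and let $Y/k$ be any smooth projective threefold. Let $M\subset\mathbb A^3_k$ be the open set where $0,1,a_1,a_2,a_3$ are distinct. Let $\mathcal C\to M$ be the family of genus two curves
$$y^2=x(x-1)(x-a_1)(x-a_2)(x-a_3),$$
with its section $\infty$. The map from $M$ to the moduli stack of genus two curves is étale, so the Kodaira–Spencer map is an isomorphism.

Put $K=\overline{k(M)}$. Let $C/K$ be the geometric generic fibre, $J$ its Jacobian, and $X=C\times Y_K$.

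**Theorem 4.1.** *For every admissible $\lambda:CH_1(Y)\to\mathbb Z$ there is a regular homomorphism $\phi_\lambda:A^3(X)\to J(K)$ such that*
$$\phi_\lambda(\xi\times z)=\lambda(z)\,\xi\qquad\text{for all }\xi\in J(K),\ z\in CH_1(Y).$$

Fix $\lambda$. It kills algebraically trivial cycles, since these form a divisible group.

### The divisor class of a null correspondence

Let $W/k$ be smooth projective and let $Z\in CH^3(W\times Y)$ be null. By admissibility and the duality between divisors and curves, there is a unique class $D(Z)\in NS(W)_{\mathbb Q}$ such that
$$D(Z)\cdot\gamma=\lambda(Z_*\gamma)\qquad\text{for all }\gamma\in CH_1(W).$$

**Lemma 4.2.**

1. *$D(Z)$ has integer degree on every curve.*
2. *$D$ is additive and commutes with pull-back by morphisms of smooth projective varieties.*
3. *If $Z$ vanishes on $U\times Y$ for a dense open $U\subset W$, then $D(Z)$ is the class of a divisor with integer coefficients supported on $W\setminus U$.*
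4. *For a divisor $G$ on $W$ and $z\in CH_1(Y)$, the class $G\times z$ is null and $D(G\times z)=\lambda(z)G$.*

*Proof.* Part 1 is immediate, and part 2 is the projection formula. In part 4, the class vanishes over a dense open subset, so it is null, and $(G\times z)_*\gamma=(G\cdot\gamma)z$.

For part 3, the localization sequence reduces us to a prime cycle $Z$ whose image $\Delta\subset W$ avoids $U$. Let $i:\tilde\Delta\to W$ be a resolution of $\Delta$, and let $Z'\subset\tilde\Delta\times Y$ be the strict transform of $Z$. Then $Z_*\gamma=Z'_*(i^*\gamma)$.

If $\Delta$ has codimension at least two, then $i^*\gamma=0$. Otherwise $i^*\gamma$ is a zero-cycle of degree $\Delta\cdot\gamma$. All points of $\tilde\Delta$ are algebraically equivalent, so $D(Z)=\lambda(Z'_*[\mathrm{pt}])\,\Delta$. ∎

Now let $U$ be smooth quasi-projective and let $Z\in CH^3(U\times Y)$ be null. Extend $Z$ over a smooth projective compactification of $U$, apply $D$, and restrict to $U$. This gives a $\mathbb Q$-divisor class $D(Z)$ on $U$ modulo algebraic equivalence. By parts 2 and 3 of the lemma, it is independent of the choices and commutes with pull-back.

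### Normalized families

Let $(P,o)$ be a pointed smooth projective curve over $K$. Call $Z\in CH^3(P\times C\times Y_K)$ **normalized** if it restricts to zero on $o\times C\times Y_K$ and on $P\times\infty\times Y_K$.

Such a class spreads out over a connected affine étale $M'\to M$. We obtain a pointed smooth projective curve $\mathcal P\to M'$ and a class
$$\mathcal Z\in CH^3(U\times Y),\qquad U=\mathcal P\times_{M'}\mathcal C_{M'}.$$
We choose $M'$ so that both restrictions of $\mathcal Z$ vanish. The next lemma is the reason for using genus two: its analogue for elliptic curves is false.

**Lemma 4.3.** *The class $\mathcal Z$ is null.*

*Proof.* Let $\eta\in H^0(U,\Omega^3_{U/k})$ lie in the image of $\mathcal Z^*$. It restricts to zero on $o\times\mathcal C$ and on $\mathcal P\times\infty$. We show that any 3-form with this property is zero.

Let $\pi:U\to M'$ be the projection. The sheaf $\Omega^3_{U/k}$ has a decreasing filtration $L^\bullet$ with graded pieces $\pi^*\Omega^i_{M'}\otimes\Omega^{3-i}_{U/M'}$ for $i=1,2,3$. Let $\eta_1$ be the image of $\eta$ in the first piece. Since $\eta_1$ lifts to $L^1/L^3$, it is killed by the connecting map
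$$\Omega^1_{M'}\otimes\pi_*\Omega^2_{U/M'}\to\Omega^2_{M'}\otimes R^1\pi_*\Omega^1_{U/M'}.$$
This map is contraction with the Kodaira–Spencer class, followed by the wedge product on $M'$.

Work at a point $m\in M'(k)$, with fibre $P_m\times C_m$. Put $H=H^0(C_m,\omega_{C_m})$, and identify the cotangent space of $M'$ with $R=H^0(C_m,\omega_{C_m}^{2})$. Then
$$\eta_1(m)\in H^0(\omega_{P_m})\otimes R\otimes H.$$
The Kodaira–Spencer classes of the two factors contribute to different Künneth summands of $H^1(P_m\times C_m,\Omega^1)$. The contribution of $C_m$ is, up to sign, the identity of $H^0(\omega_{P_m})$ tensored with
$$R\otimes H\to\mathrm{Hom}(H,\textstyle\bigwedge^2R),\qquad r\otimes\alpha\mapsto(\beta\mapsto r\wedge\alpha\beta).\tag{2}$$

The map (2) is injective. To see this, let $\alpha_1,\alpha_2$ be a basis of $H$, and suppose that
$$r_1\wedge\alpha_1\beta+r_2\wedge\alpha_2\beta=0\qquad\text{for all }\beta\in H.$$
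For $\beta\neq0$, the elements $\alpha_1\beta$ and $\alpha_2\beta$ are independent. Wedging with each of them shows that $r_1,r_2\in\beta H$. Every point of $C_m$ is a zero of some nonzero $\beta$, so $r_1=r_2=0$.

Thus $\eta_1=0$. The image of $\eta$ in the second graded piece is a section of
$$\Omega^2_{M'}\otimes\pi_*\Omega^1_{U/M'}.$$
The bundle $\pi_*\Omega^1_{U/M'}$ is the direct sum of the Hodge bundles of $\mathcal P$ and $\mathcal C$. The two components are detected by restriction to $\mathcal P\times\infty$ and $o\times\mathcal C$, so both vanish. Hence $\eta$ is pulled back from $M'$. Restricting to the section $(o,\infty)$ gives $\eta=0$. ∎

The class $D(\mathcal Z)$ is therefore defined. Restrict it to $P\times C$ and let it act on divisors of degree zero. This gives
$$f_Z\in\mathrm{Hom}(J(P),J)\otimes\mathbb Q.$$
Any two spreadings agree over a further étale $M''$. So $f_Z$ depends only on $Z$, and it is additive in $Z$. Call $f_Z$ *integral* if it lies in $\mathrm{Hom}(J(P),J)$.

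### Compatibility with rational equivalence

**Proposition 4.4.** *Let $Z_i$ be finitely many normalized classes, with parameter curves $P_i$, such that every $f_{Z_i}$ is integral. Let $c_i\in J(P_i)(K)$. If $\sum_i Z_{i*}c_i=0$ in $CH^3(X)$, then $\sum_i f_{Z_i}(c_i)=0$ in $J(K)$.*

*Proof.* **Step 1: reduction to a one-parameter family.** Write $c_i=\sum_j n_{ij}p_{ij}$, where $p_{ij}\in P_i(K)$ and $\sum_jn_{ij}=0$. Choose a line bundle $L_i$ on $P_i\times C$ inducing $f_{Z_i}$.

Spread everything out over one connected affine étale $M'\to M$. The points $p_{ij}$ define maps
$$s_{ij}:\mathcal C_{M'}\to\mathcal P_i\times_{M'}\mathcal C_{M'}.$$
We may assume that
$$\sum_{i,j}n_{ij}s_{ij}^*\mathcal Z_i=0\quad\text{in }CH^3(\mathcal C_{M'}\times Y).\tag{3}$$
The class $D(\mathcal Z_i)-[L_i]$ induces the zero homomorphism of relative Jacobians over $M'$, since it does so generically.

The line bundle $L=\bigotimes_{i,j} s_{ij}^*L_i^{\otimes n_{ij}}$ defines a section of the relative Jacobian of $\mathcal C_{M'}$. Its generic value is $\sum_i f_{Z_i}(c_i)$, and we must show that it is zero. Every $k$-point of $M'$ lies on a connected component $B^\circ$ of a fibre of $(a_1,a_2):M'\to\mathbb A^2$. Such a component is a smooth curve on which $a_3$ is nonconstant. It suffices to show that the section vanishes at the generic point of each $B^\circ$. This may be checked after a finite extension of $k(B^\circ)$.

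By semistable reduction, there is such an extension $k(B)$, with $B$ smooth projective, over which all our curves have regular projective models with reduced nodal fibres. We may assume that all fibre components are smooth. From now on, $\mathcal P_i$ and $\mathcal C$ denote these surfaces over $B$.

**Step 2: the shape of the divisor classes.** Fix $i$. The threefold $\mathcal P_i\times_B\mathcal C$ is singular exactly at pairs of nodes of fibres. There it has the local equation $x_1x_2=y_1y_2$. Blowing up these points gives a smooth projective threefold $W_i$, with exceptional quadrics $Q$ and projections $p:W_i\to\mathcal P_i$ and $q:W_i\to\mathcal C$.

Pull $\mathcal Z_i$ back over a dense open subset of $B$ and extend it to $W_i\times Y$. The resulting class is null. Let $D_i\in NS(W_i)_{\mathbb Q}$ be its divisor class.

Let $G_i$ be a divisor on $W_i$ with integer coefficients that represents $L_i$ on the generic fibre. On that fibre, $D_i-G_i$ induces the zero homomorphism. By the seesaw principle, we have a numerical equivalence
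$$D_i\equiv G_i+p^*H_i+q^*H_i'+\sum m_{uv}W_{uv}+\sum m_QQ.\tag{4}$$
Here $H_i$ and $H'_i$ are $\mathbb Q$-divisors, and the coefficients $m_{uv},m_Q$ are rational. The divisor $W_{uv}$ is the strict transform of $P_u\times C_v$, where $P_u$ and $C_v$ are components of fibres over the same point of $B$.

Consider the quadric $Q$ over a point of $(P_u\cap P_{u'})\times(C_v\cap C_{v'})$. The divisors $W_{uv}$ and $W_{u'v'}$ meet $Q$ in lines of one ruling. The divisors $W_{u'v}$ and $W_{uv'}$ meet it in lines of the other ruling.

Let $\varepsilon$ be the difference of two lines from opposite rulings. It has degree zero on every exceptional quadric, and on every divisor pulled back by $p$ or $q$. Both $D_i\cdot\varepsilon$ and $G_i\cdot\varepsilon$ are integers, the first by Lemma 4.2(1). So (4) gives
$$m_{uv}-m_{u'v}-m_{uv'}+m_{u'v'}\in\mathbb Z.$$

The fibres are connected. Summing along chains of components, we get the same relation for all $u,u',v,v'$ over a given point of $B$. Hence there are rational numbers $r_u$ and $r'_v$ with
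$$m_{uv}-r_u-r'_v\in\mathbb Z.$$
Since the fibres are reduced, $p^*P_u=\sum_vW_{uv}$ and $q^*C_v=\sum_uW_{uv}$ up to exceptional quadrics. We can therefore absorb the $r_u$ into $H_i$, the $r'_v$ into $H_i'$, and the remaining integers into $G_i$. This gives
$$D_i\equiv G_i+p^*H_i+q^*H'_i+\sum m_QQ,\tag{5}$$
where $G_i$ still has integer coefficients and still represents $L_i$ on the generic fibre.

**Step 3: restriction to the sections.** Sections of the regular surface $\mathcal P_i\to B$ avoid the nodes of fibres. So each $s_{ij}$ extends to a morphism $\mathcal C\to W_i$ that misses the quadrics.

The class $s_{ij}^*p^*H_i$ is numerically a rational multiple of a fibre $\Phi$ of $\mathcal C\to B$. Also $s_{ij}^*q^*H_i'=H_i'$, and these terms cancel because $\sum_jn_{ij}=0$. Thus (5) gives
$$\sum n_{ij}s_{ij}^*D_i\equiv\sum n_{ij}s_{ij}^*G_i+r\Phi\qquad\text{for some }r\in\mathbb Q.$$
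By (3) and parts 2 and 3 of Lemma 4.2, the left side is the class of a vertical divisor $N$ with integer coefficients. Intersecting with the section $\infty$ shows that $r\in\mathbb Z$.

Therefore
$$\sum n_{ij}s_{ij}^*G_i+r\Phi-N$$
defines a numerically trivial line bundle on $\mathcal C$, which agrees with $L$ on the generic fibre. Apply Lemma 2.2 with $t=a_3$ and $(e_i)=(0,1,a_1,a_2)$. It shows that this bundle is pulled back from $B$. So $L$ is trivial on the generic fibre. ∎

**Corollary 4.5.** *For every normalized $Z$, the element $f_Z$ is integral.*

*Proof.* Choose $n\ge1$ such that $f_{nZ}=nf_Z$ is integral. For $c\in J(P)[n]$ we have $(nZ)_*c=Z_*(nc)=0$. Proposition 4.4 shows that $f_{nZ}$ kills $J(P)[n]$. Hence $f_{nZ}$ is divisible by $n$ in $\mathrm{Hom}(J(P),J)$. ∎

### Proof of Theorem 4.1

**Definition of $\phi_\lambda$.** Let $(P,o)$ be a pointed curve and let $Z\in CH^3(P\times X)$ be arbitrary. Let $\epsilon_P$ and $\epsilon_C$ be the maps contracting the factors $P$ and $C$ to $o$ and $\infty$. Then
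$$Z^\natural=(1-\epsilon_P^*)(1-\epsilon_C^*)Z$$
is normalized, and $Z^\natural_*c=(1-\epsilon_C^*)Z_*c$ for $c\in J(P)$. Define
$$\phi_\lambda\Big(\sum_iZ_{i*}c_i\Big)=\sum_if_{Z_i^\natural}(c_i).$$
The right side makes sense by Corollary 4.5. If $\sum Z_{i*}c_i=0$, then $\sum Z^\natural_{i*}c_i=0$, so the right side vanishes by Proposition 4.4. Thus $\phi_\lambda:A^3(X)\to J(K)$ is a well-defined homomorphism.

**The value on products.** Take $(P,o)=(C,\infty)$ and $Z=\Delta_C\times z$. Then
$$Z^\natural=(\Delta_C-\infty\times C-C\times\infty)\times z.$$
Lemma 4.2(4) gives $f_{Z^\natural}=\lambda(z)\,\mathrm{id}_J$. Hence $\phi_\lambda(\xi\times z)=\lambda(z)\xi$.

**Regularity.** Let $U/K$ be a smooth variety and let $Z\in CH^3(U\times X)$. Regularity is local on $U$, and cycles extend to compactifications, so we may assume that $U$ is projective of positive dimension. Put $\psi=\phi_\lambda\circ Z_*$ on the group $A_0(U)$ of zero-cycles of degree zero.

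Let $i:P\to U$ be a smooth complete intersection curve, with $P=U$ if $U$ is a curve. By construction, $\psi\circ i_*$ is a homomorphism of abelian varieties $J(P)\to J$. The natural map $\pi_P:J(P)\to\mathrm{Alb}(U)$ is surjective.

Roitman's theorem [Ro] states that $\mathrm{alb}:A_0(U)\to\mathrm{Alb}(U)(K)$ is bijective on torsion. So $i_*$ kills the torsion points of $\ker\pi_P$. These are Zariski dense in $\ker\pi_P$. Hence
$$\psi\circ i_*=g_P\circ\pi_P$$
for a homomorphism of abelian varieties $g_P:\mathrm{Alb}(U)\to J$.

Since $\pi_P$ is surjective on torsion, $g_P$ agrees on torsion points with $\psi\circ(\mathrm{alb}|_{\rm tors})^{-1}$. So $g=g_P$ is independent of $P$. Any two points $u,u_0$ lie on such a curve $P$. Therefore
$$\phi_\lambda(Z_u-Z_{u_0})=g(\mathrm{alb}(u-u_0)),$$
which is a morphism in $u$. ∎

## 5. Proofs of the main results

**Proof of Theorem A.** First treat $t,a_1,a_2,a_3$ as indeterminates over $\mathbb C$. Take $k$, $Y$ and $\rho$ from Proposition 3.1. Choose a basis of $\Lambda$, and lift it to classes $z_j\in CH_1(Y)$. Let $\lambda_i$ be the coordinates of $\rho$ in this basis. They are admissible, and $\lambda_i(z_j)=\delta_{ij}$. Theorem 4.1 gives the required maps $\phi_i=\phi_{\lambda_i}$ over
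$$K=\overline{\mathbb C(t,a_1,a_2,a_3)}.$$

Let $k_0$ be the given countable field of definition of $S$. Send the four indeterminates to the four given complex numbers. This defines an embedding $k_0(t,a_1,a_2,a_3)\to\mathbb C$. It extends to an isomorphism $K\cong\mathbb C$, because both fields are algebraically closed of transcendence degree $2^{\aleph_0}$ over this subfield. The isomorphism carries our variety, cycles and regular homomorphisms to those of the statement. ∎

**Proof of Theorem D.** Transport Proposition 3.1 to $\mathbb C$ in the same way. The group of 1-cycles modulo homological equivalence is finitely generated. So the image under $\rho$ of the homologically trivial cycles is a subgroup of infinite rank in $\Lambda$, and it is free. Since $\rho$ kills algebraically trivial cycles, the Griffiths group surjects onto this free group. The surjection splits. ∎

**Proof of Theorem B.** (1) Let $S$ be the Fermat quartic. Let $\sigma$ act on $C\times E$ by the hyperelliptic involution and by $[-1]_E$. Let $b:\tilde V\to C\times E$ be the blow-up of its 24 fixed points, and let $\pi:\tilde V\to S'=\tilde V/\sigma$ be the quotient.

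The surface $S'$ is smooth. It has an elliptic fibration over $\mathbb P^1$ with a section and with simply connected singular fibres, of type $I_0^*$. So $S'$ is simply connected. Therefore $X'=S\times S'$ is simply connected and has no integral cohomology in odd degrees.

After taking products with $S$, we have correspondences
$$u=\pi_*b^*:A^3(X)\to A^3(X'),\qquad v=b_*\pi^*:A^3(X')\to A^3(X),$$
with $vu=1+\sigma^*$. The hyperelliptic involution acts on $J$ as $-1$, and $\lambda_i([-1]_E^*z)=-\lambda_i(z)$. Hence
$$\phi_i\big(vu(\xi\times z_j)\big)=2\delta_{ij}\xi.$$
So the regular homomorphism $(\phi_1v,\dots,\phi_Nv):A^3(X')\to J^N$ is surjective for every $N$.

For $3\le p\le d-1$, the projective bundle formula gives a correspondence inducing a surjection $A^p(X'\times\mathbb P^{d-4})\to A^3(X')$. Thus $X'\times\mathbb P^{d-4}$ has the required properties.

(2) Let $S$ be an abelian surface, and put $A=J\times S\times E$. Restriction along $C\subset J$ gives a map $A^3(A)\to A^3(X)$. A Poincaré divisor on $J\times C$ gives a map $A^4(A)\to A^3(X)$. Both images contain every $\xi\times z_j$. So $A^3(A)$ and $A^4(A)$ are unbounded, which proves the case $d=5$.

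For any smooth projective $V$, restriction and push-forward give surjections from $A^p(V\times E)$ and $A^{p+1}(V\times E)$ onto $A^p(V)$. The remaining cases follow by induction on $d$. ∎

**Proof of Corollary C.** Since $J(\mathbb C)$ is divisible, each $\phi_i$ extends to a homomorphism on $CH^3(X)$. For $U$ smooth and $Z\in CH^3(U\times X)$, the map $u\mapsto\phi_i(Z_u)$ is then a morphism $U\to J$. This assignment commutes with finite correspondences, as one checks on closed points. So it defines a morphism $CH^3_{/X}\to J$ of sheaves with transfers.

The functor $\mathrm{Alb}$ is left adjoint to the inclusion of 1-motivic sheaves [ABV, §1.3]. We therefore get morphisms
$$\bar\phi_i:\mathrm{Alb}(CH^3_{/X})\to J.$$
The cycle $\Delta_C\times z_j$ defines a morphism $\mathbb Z_{tr}(C)\to CH^3_{/X}$. Apply $\mathrm{Alb}$ and restrict to the identity component $J$ of the Albanese scheme of $C$. This gives $s_j:J\to\mathrm{Alb}(CH^3_{/X})$ with $\bar\phi_is_j=\delta_{ij}$.

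So $J^N$ is a direct summand of the sheaf, and of its connected part, for every $N$. A finitely generated 1-motivic sheaf is a quotient of a finite-dimensional group scheme with finitely generated component group. It cannot surject onto every $J^N$. ∎

## References

[ABV] J. Ayoub, L. Barbieri-Viale, *1-motivic sheaves and the Albanese functor*, J. Pure Appl. Algebra 213 (2009).

[ACV1] J. Achter, S. Casalaina-Martin, C. Vial, *A functorial approach to regular homomorphisms*, arXiv:1911.09911.

[ACV2] J. Achter, S. Casalaina-Martin, C. Vial, *The Walker Abel–Jacobi map descends*, arXiv:2101.07506.

[CG] X. Chen, F. Gounelas, *Curves of maximal moduli on K3 surfaces*, arXiv:2007.01735.

[Cl] H. Clemens, *Homological equivalence, modulo algebraic equivalence, is not finitely generated*, Publ. Math. IHÉS 58 (1983).

[Di] H. Diaz, *The Chow group mod ℓ for a product of elliptic curves*, arXiv:1707.00220.

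[Fu] L. Fuchs, *Infinite Abelian Groups*, Vol. I, Academic Press, 1970.

[GMV] M. Green, J. Murre, C. Voisin, *Algebraic Cycles and Hodge Theory*, Lecture Notes in Math. 1594, 1994.

[Ka1] B. Kahn, *On the universal regular homomorphism in codimension 2*, Ann. Inst. Fourier 71 (2021).

[Ka2] B. Kahn, *Albanese kernels and Griffiths groups*, with an appendix by Y. André, arXiv:1711.04335.

[Li] D. Lieberman, *Numerical and homological equivalence of algebraic cycles on Hodge manifolds*, Amer. J. Math. 90 (1968).

[Mu] J. Murre, *Applications of algebraic K-theory to the theory of algebraic cycles*, in Lecture Notes in Math. 1124, 1985.

[No] M. Nori, *Cycles on the generic abelian threefold*, Proc. Indian Acad. Sci. Math. Sci. 99 (1989).

[OS] J. C. Ottem, F. Suzuki, *A pencil of Enriques surfaces with non-algebraic integral Hodge classes*, arXiv:1906.08994.

[Ro] A. Roitman, *The torsion of the group of 0-cycles modulo rational equivalence*, Ann. of Math. 111 (1980).

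[Sa] P. Samuel, *Relations d'équivalence en géométrie algébrique*, Proc. ICM 1958.

[Sch] C. Schoen, *On certain exterior product maps of Chow groups*, Math. Res. Lett. 7 (2000).

[Su] F. Suzuki, *Factorization of the Abel–Jacobi maps*, Épijournal Géom. Algébrique 5 (2021), Art. 20.

[To] B. Totaro, *Complex varieties with infinite Chow groups modulo 2*, Ann. of Math. 183 (2016).

[Wa] M. Walker, *The morphic Abel–Jacobi map*, Compos. Math. 143 (2007).
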